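\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Oc}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\vt}{\vartheta}
\newcommand{\nr}[1]{\lVert #1\rVert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Relaxation for a perturbed Gross-Pitaevskii equation]
{On the relaxation to the ground state of a locally perturbed Gross-Pitaevskii equation}
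\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-dimensional Gross-Pitaevskii equation with nonzero background and a potential given by an arbitrary compactly supported real measure. We prove that the ground state is asymptotically stable in the energy space, without any spectral assumption. This follows from a nonlinear Huygens principle: the local size of the perturbation around time $t$ is controlled, up to an exponentially small term, by the initial energy in $|x|>vt$, for any subsonic speed $v$. For localized perturbations a single ground state is stable without modulation of the phase, and the phase has a limit. This answers a question of Ianni, Le Coz and Royer. For exponentially localized perturbations the convergence is exponential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Gross-Pitaevskii equation with an impurity,
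\begin{equation}\label{gp}
iu_t+u_{xx}-Vu+2(1-|u|^2)u=0,\qquad |u(t,x)|\to1\ \text{ as }|x|\to\infty,
\end{equation}
where $u:\R\times\R\to\C$ and $V$ is a finite real measure supported in an interval $[-R_V,R_V]$. Nothing is assumed on the sign, size or symmetry of $V$. The equation describes a condensate in contact with a localized obstacle. In this normalization the speed of sound is $2$.

When $V=0$ the equation is integrable. Its solitons are asymptotically stable in the energy space, modulo the symmetries and without a rate, by results of B\'ethuel, Gravejat and Smets \cite{BGS,GS}. For smooth decaying perturbations, G\'erard and Zhang \cite{GZ} proved stability of the black soliton without change of phase, and Cuccagna and Jenkins \cite{CJ} obtained asymptotics with error $O(t^{-1})$ in subsonic cones. Holmer and Zhang \cite{HZ} recently described the phase on the whole line for data satisfying two threshold conditions.

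Much less is known when $V\neq0$. Steady flows past obstacles are studied in \cite{Ha,Ma,ALM}, and the Cauchy problem and stability questions for moving impurities in \cite{AC1,AC2}. For $V=\gamma\delta$, Ianni, Le Coz and Royer \cite{ILR} solved the Cauchy problem, classified the stationary states, and showed that the circle of energy minimizers is stable. (Their normalization is reduced to ours by considering $u(2t,\sqrt2x)$.) They asked whether one minimizer is stable by itself, with no change of phase, under localized perturbations, and noted that the method of \cite{GZ} is not available. On a zero background, asymptotic stability with a Dirac potential is treated in \cite{CM,MMS}, and perturbations of inverse scattering in \cite{DZ,CLT}. A nonzero background brings another difficulty. The nonlinearity is quadratic in the perturbation, and arbitrarily small data may emit solitons, so the radiation cannot be compared with a linear wave.

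We work in the space $\Ec$ of functions $u\in H^1_{\rm loc}(\R)$ with $E_0(u)<\infty$, where
\[
E_V(u)=\int_\R\big(|u'|^2+(1-|u|^2)^2\big)dx+\int_\R|u|^2dV,
\]
and we use the distance of \cite{ILR},
\[
d_0(u_1,u_2)=\nr{u_1'-u_2'}_{L^2}+|u_1(0)-u_2(0)|+\nr{|u_1|^2-|u_2|^2}_{L^2}.
\]
Each $u_0\in\Ec$ generates a global solution $u$ (see Section \ref{sec:stat}). The localization of $u_0$ is measured by its \emph{tail}
\[
\Tc(R)=\Big(\int_{|x|>R}\big(|u_0'|^2+(1-|u_0|^2)^2\big)dx\Big)^{1/2}.
\]

\subsection{The Ground State}

A \emph{stationary state} is a real function $Q\in\Ec$ which solves \eqref{gp}. We set
\[
L_-=-\partial_x^2+V-2(1-Q^2),\qquad L_+=L_-+4Q^2,
\]
and we introduce the condition
\begin{equation}\label{S}\tag{S}
\text{if $\omega\in\R$, $p,q\in H^1(\R)$, $L_+p=\omega q$ and $L_-q=\omega p$, then $p=q=0$.}
\end{equation}
It excludes eigenvalues of the linearized flow embedded in the continuous spectrum. For the ground state it always holds.

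\begin{proposition}[The Ground State]\label{prop:ground}
There is a stationary state $Q_V>0$ such that the minimizers of $E_V$ are the functions $e^{i\theta}Q_V$, $\theta\in\R$. It satisfies \eqref{S}. If $V=\gamma\delta$ with $\gamma\ne0$, the kink $\tanh x$ also satisfies \eqref{S}.
\end{proposition}

For $V=\gamma\delta$, $Q_V$ is the state called $b_\gamma$ (if $\gamma>0$) or $\tilde b_\gamma$ (if $\gamma<0$) in \cite{ILR}. Here is our first main result.

\begin{theorem}[Asymptotic Stability]\label{thm:stab}
There is $\e_0>0$ such that the following assertions hold whenever $d_0(u_0,Q_V)\le\e\le\e_0$.
\begin{enumerate}[(i)]
\item \emph{(Energy space)} There is a function $\theta$ such that $e^{-i\theta(t)}u(t)\to Q_V$ locally uniformly as $t\to+\infty$.
\item \emph{(Localized data)} If $\Tc(R)\le KR^{-\alpha}$ for all $R>0$, with $\alpha>1$, then
\[
\sup_{t\in\R}d_0(u(t),Q_V)\le C_\alpha\big(\e+K^{1/\alpha}\e^{1-1/\alpha}\big).
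\]
Moreover $\theta(t)=\theta_\infty+O(t^{1-\alpha})$ for some $\theta_\infty\in\R$, so that $u(t)\to e^{i\theta_\infty}Q_V$ locally uniformly.
\item \emph{(Exponential relaxation)} If $\Tc$ decays exponentially, there are $c,C>0$ such that
\[
\sup_{|x|\le ct}|u(t,x)-e^{i\theta_\infty}Q_V(x)|\le Ce^{-ct},\qquad t\ge0.
\]
\end{enumerate}
\end{theorem}

Part (ii) answers the question of \cite{ILR}. Some localization is necessary.

\begin{proposition}[Drift of the Phase]\label{prop:drift}
There are data $u_{0,n}$ with $d_0(u_{0,n},Q_V)\to0$, whose tails are uniformly $O(R^{-1/2})$, such that $\liminf_n\sup_{t\ge0}d_0(u_n(t),Q_V)>0$.
\end{proposition}

We do not decide the range $\frac12<\alpha\le1$.

\subsection{The Huygens Principle}

Theorem \ref{thm:stab} comes from an estimate which turns spatial decay of the data into time decay of the solution.

\begin{theorem}[Huygens Principle]\label{thm:huy}
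Let $Q$ be a stationary state satisfying \eqref{S} and let $0<v<2$. There are $\e_0,\nu,c,C>0$ with the following property. If $0<\e\le\e_0$ and $u$ is a solution of \eqref{gp} in $\Ec$ such that
\begin{equation}\label{close}
\inf_{\theta\in\R}\nr{u(t)-e^{i\theta}Q}_{H^1(x-1,x+1)}\le\e\qquad\text{for all }t\ge0,\ x\in\R,
\end{equation}
then there is a $C^1$ function $\theta$ such that for all $T\ge0$
\begin{equation}\label{huy}
\int_T^{T+1}\Big(\nr{e^{-\nu|x|}(u(t)-e^{i\theta(t)}Q)}_{L^2}^2+|\theta'(t)|^2\Big)dt
\le C\big(\Tc(vT)+\e e^{-cT}\big)^2.
\end{equation}
\end{theorem}

\begin{remark}
The state $Q$ need not be stable. For instance, the theorem applies to every solution which stays near the kink pinned by a Dirac potential.
\end{remark}

Linear waves have group velocities of modulus at least $2$. Hence \eqref{huy} says that the waves which leave the impurity do not send anything back, in spite of their nonlinear interactions. Our proof of this fact uses that the equation, though not integrable, has a Lax pair on each side of $\supp V$.

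We first bound the solution by its incoming part, through a linear estimate. We then take the two Weyl solutions of the Zakharov-Shabat operator associated with the tail of $u_0$, and transport them by the Lax pair along a subsonic line. Along such a line they keep their Herglotz property, in the part of the spectral plane which corresponds to incoming waves. Their reflection coefficient is conserved, hence small. A Cauchy formula turns this into a bound on the incoming part of $u(t)$.

Several ingredients are borrowed. Trace formulas based on the argument of a Green function are those of Gesztesy and Simon \cite{GeSi}. The expression of the reflection coefficient by Weyl functions is in \cite{GNP}, and the rigidity of reflectionless pairs is central in \cite{Re}. Rough potentials are reached by semicontinuity, in the spirit of Deift and Killip \cite{DK}. Integration of both Lax equations along paths is familiar from \cite{FIS}, and exponential weights from \cite{PW}.

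The paper is organized in the following way. Section \ref{sec:stat} contains the proof of Proposition \ref{prop:ground}. We choose the phase in Section \ref{sec:mod} and prove the linear estimate in Section \ref{sec:lin}. Section \ref{sec:lax} deals with the Lax pair and Section \ref{sec:in} with the incoming waves. The main results are deduced in Section \ref{sec:proofs}.

\begin{notation}
We write $I_x=(x-1,x+1)$ and $\nr f_\nu=\nr{e^{-\nu|x|}f}_{L^2}$, and $L^2_\nu$ is the corresponding space. Given $v\in(0,2)$, we fix
\begin{equation}\label{param}
\la_0\in\Big(\frac{2+v}4,1\Big),\quad \ka_0=\sqrt{1-\la_0^2},\quad c_1=\ka_0(2\la_0-v),\quad \nu=\min\Big(\frac{c_1}2,\frac{\ka_0}4\Big).
\end{equation}
Implicit constants may depend on $V$, $Q$ and $v$, but not on $\e$, $t$ or the spectral parameter $\la$.
\end{notation}

\section{The Stationary States}\label{sec:stat}

\subsection{The Cauchy Problem and the Minimizers}

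The Cauchy problem is solved by a standard argument. Write $u_0\in u_*+H^1$, where $u_*\in\Ec$ vanishes on $\supp V$ and $u_*'\in H^2$. Then $u-u_*$ solves a Schr\"odinger equation for $-\partial_x^2+V$, whose form domain is $H^1$, with a nonlinearity which is Lipschitz on bounded sets of $H^1$. This gives a unique local solution in $u_0+C(H^1)$, and $E_V$ is conserved. Since $\nr u_{L^\infty}^2\lesssim1+E_0(u)^{2/3}$ by \cite[Lemma 2.1]{ILR}, $E_V$ controls $E_0$. The nonlinearity thus stays bounded in $H^1$, and the solution is global.

A stationary state is Lipschitz and does not vanish identically on any interval. For $|x|>R_V$ it satisfies $Q'^2=(1-Q^2)^2$. If $Q(+\infty)=1$, then
\begin{equation}\label{Qtail}
Q'=1-Q^2\quad\text{and}\quad Q=1+O(e^{-2x})\qquad\text{for }x>R_V.
\end{equation}
The other cases follow by changing the sign of $Q$ or of $x$.

Minimizing sequences for $E_V$ are bounded in $H^1_{\rm loc}$, so a minimizer exists by lower semicontinuity. Its modulus $Q=Q_V$ is again a minimizer, hence a stationary state. At a zero of $Q$, the derivative would be continuous and would vanish, forcing $Q\equiv0$. Thus $\inf Q>0$. Testing the equation against $Q(|f|^2-1)$ gives the identity of Lassoued and Mironescu \cite{LM},
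\begin{equation}\label{LM}
E_V(Qf)-E_V(Q)=\int_\R\big(Q^2|f'|^2+Q^4(1-|f|^2)^2\big)dx,\qquad f\in\Ec.
\end{equation}
Hence the minimizers are exactly the functions $e^{i\theta}Q_V$.

\subsection{Absence of Embedded Eigenvalues}

\begin{proof}[End of the proof of Proposition \ref{prop:ground}]
Suppose first that \eqref{S} fails for some $\omega\neq0$. We may take $\omega>0$. Define $m>2$ and $k>0$ by $\omega=km$ and $m^2=k^2+4$. Near $+\infty$ the system has a basis of solutions behaving like $e^{\pm ikx}$ and $e^{\pm mx}$, so its square integrable solutions form a line. By direct computation from \eqref{Qtail}, this line is spanned on $x>R_V$ by
\begin{equation}\label{mode}
q=\omega e^{-mx}(m+2Q),\qquad p=-me^{-mx}(m^2+2mQ-2Q').
\end{equation}
For $Q=Q_V$, the functions $y_1=q/Q$ and $y_2=-p/Q$ satisfy on $\R$
\[
(Q^2y_1')'=\omega Q^2y_2,\qquad (Q^2y_2')'=\omega Q^2y_1+4Q^4y_2.
\]
They are positive and decreasing near $+\infty$. As long as both are positive, $Q^2y_1'$ and $Q^2y_2'$ are increasing. So $y_1$ and $y_2$ are positive and decreasing on all of $\R$, which contradicts $p,q\in L^2$.

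For the kink we may assume that $(p,q)$ is even or odd. By \eqref{mode}, $q(0)\neq0$, so it is even. The jump condition then requires $q'/q=p'/p$ at $0^+$. But these quotients are $-m+2/m$ and $-m+2m/(m^2-2)$, which differ.

Let now $\omega=0$. Nonzero solutions of $L_-q=0$ are asymptotic to nonzero affine functions, so $q=0$. For $Q_V$ we have $L_-\ge0$, hence $L_+>0$ and $p=0$. For the kink, $p$ must be a multiple of $Q'$, and the jump condition forces $p=0$.
\end{proof}

\section{Modulation of the Phase}\label{sec:mod}

From now on $Q$ and $u$ are as in Theorem \ref{thm:huy} and $\e$ is small. Fix an even function $\chi\in C_0^\infty(-1,1)$ with $\chi\ge0$ and $\chi\ne0$. Then $\inf\chi*Q^2>0$. By \eqref{close} we can choose a continuous argument $\vt(t,x)$ of $\chi*(Qu(t))$. We set
\[
\theta(t)=\vt(t,0),\qquad u=e^{i\vt}(Q+z),\qquad w=p+iq=z+iQ(\vt-\theta),
\]
with $p,q$ real, and
\[
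D(t)=\nr{z(t)}_\nu+\nr{\vt_x(t)}_\nu,\qquad \ell(q)=\int_\R\chi Qq\,dx.
\]

\begin{lemma}[Modulation]\label{lem:mod}
The following assertions hold.
\begin{enumerate}[(i)]
\item For all $t$ and $x$, we have $\nr z_{H^1(I_x)}\lesssim\e$ and
\[
(|\vt_t|+|\vt_x|+|\vt_{xx}|)(t,x)\lesssim\nr z_{L^2(I_x)}+\nr{\vt_x}_{L^2(I_x)}\lesssim\e.
\]
\item We have $\nr w_\nu\simeq D\lesssim\e$, $|\ell(q)|\lesssim\e D$, and
\[
|\theta'|+\nr{\vt-\theta}_\nu+\nr{u-e^{i\theta}Q}_\nu\lesssim D.
\]
\item There is $N$ with $\nr N_\nu\lesssim\e D$ such that
\begin{equation}\label{eqw}
L_+p+q_t+\theta'Q=-\Re N,\qquad L_-q-p_t=-\Im N.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $(t,x)$ and write $u=e^{i\beta}(Q+g)$, where $\beta\in\R$ minimizes $\nr g_{L^2(I_x)}$. Near $x$ and modulo $2\pi$,
\[
\vt-\beta=\arg\Big(1+\frac{\chi*(Qg)}{\chi*Q^2}\Big),
\]
so $|\vt_x|+|\vt_{xx}|\lesssim\nr g_{L^2(I_x)}$ at $x$. With $\tilde\chi=\chi(x-\cdot)$, the equations of $u$ and $Q$ give
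\[
\partial_t\big(\chi*(Qu)\big)=i\int u\big(\tilde\chi''Q+2\tilde\chi'Q'+2(Q^2-|u|^2)\tilde\chi Q\big)dy.
\]
The right side vanishes when $g=0$, so $|\vt_t|$ obeys the same bound. Finally, $\nr g_{L^2(I_x)}$ is at most $\e$, and it is also $\lesssim\nr z_{L^2(I_x)}+\nr{\vt_x}_{L^2(I_x)}$. Together with \eqref{close}, this proves (i).

Integrating from $0$ gives $\nr{\vt-\theta}_\nu\lesssim\nr{\vt_x}_\nu$, and all the upper bounds by $D$ follow. On $I_x$ we have
\[
e^{-i\vt(t,x)}u=Q+w-iQ\big(\vt(t,x)-\theta\big)+O\big(\e\nr{\vt_x}_{L^2(I_x)}\big).
\]
The integral of the left side against $\tilde\chi Q$ is real. Thus, at $x$,
\[
(\vt-\theta)\,\chi*Q^2=\chi*(Qq)+O\big(\e\nr{\vt_x}_{L^2(I_x)}\big).
\]
At $x=0$ this is the bound on $\ell(q)$. The last two formulas also give
\[
|\vt(t,x)-\theta|+\nr g_{L^2(I_x)}\lesssim\nr w_{L^2(I_x)}+\e\nr{\vt_x}_{L^2(I_x)}.
\]
Hence $D\lesssim\nr w_\nu+\e D$, which completes (ii).

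Substitution in \eqref{gp} yields $iw_t-L_-w-4Q^2p-\theta'Q=N$, with
\[
N=(\vt_t-i\vt_{xx})z-2i\vt_xz_x+\vt_x^2(Q+z)+2Q|z|^2+2(2Q\Re z+|z|^2)z.
\]
On each $I_x$ we bound $\nr{\vt_xz_x}_{L^2}$ by $\nr{\vt_x}_{L^\infty}\nr{z_x}_{L^2}$. Then (iii) follows from (i).
\end{proof}

\section{The Linear Evolution}\label{sec:lin}

Let $\Lambda=(1-\partial_x^2/4)^{1/2}$. For $Y=(p,q)$, or for $w=p+iq$, we define
\[
\Ic_\pm Y=p\mp\tfrac12\Lambda^{-1}\partial_xq.
\]
For the free linearized equation, $\Ic_+$ moves to the left and $\Ic_-$ to the right. So $\Ic_\pm$ is the wave coming in from $\pm\infty$.

A Fourier multiplier which is bounded and holomorphic in $|\Im\xi|<1$ is bounded on $L^2$ and on $e^{\pm\nu x}L^2$, hence on sums of these spaces. In particular $\Ic_+$ and $\Ic_-$ are bounded on $L^2_\nu$, and
\begin{equation}\label{oneside}
\nr{\Ic_\pm Y}_{L^2(\pm x>0)}\lesssim\nr Y_{L^2(\pm x>0)}+\nr Y_\nu.
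\end{equation}
Given $x_2>0$, we denote by $\nr\cdot_{\nu,\pm}$ the norm $\nr\cdot_\nu$ restricted to $\pm x>x_2$.

\begin{proposition}[Control by the Incoming Waves]\label{prop:lin}
Let $x_2,\eta>0$. There is $C_\eta$ with the following property. If $\omega\in\R$, $\mu\in\C$ and $Y=(p,q)\in L^2_\nu\cap H^1_{\rm loc}(\R;\C^2)$ satisfy
\[
L_+p+i\omega q+\mu Q=f_1,\qquad L_-q-i\omega p=f_2,
\]
then for all $g_\pm\in L^2(\pm x>x_2)$ we have
\[
\nr Y_\nu\le C_\eta\Big(\nr f_\nu+|\ell(q)|+\sum_\pm\nr{\Ic_\pm Y-g_\pm}_{\nu,\pm}\Big)+\eta\Big(|\mu|+\sum_\pm\nr{g_\pm}_{L^2}\Big).
\]
\end{proposition}

\begin{proof}
The system reads
\[
-Y''+\begin{pmatrix}4&i\omega\\-i\omega&0\end{pmatrix}Y=F:=f-\mu(Q,0)-VY+(1-Q^2)(6p,2q).
\]
Write $\omega=km$ with $k\in\R$ and $m=\sqrt{k^2+4}$. The matrix has the orthogonal eigenvectors $e_1=(-ik/m,1)$ and $e_2=(1,-ik/m)$, with eigenvalues $-k^2$ and $m^2$. If $F=F_1e_1+F_2e_2$, then $Y=ye_1+\mathcal RF$, where $y''=-k^2y$ and
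\[
\mathcal RF=-e_1\int_0^x\frac{\sin k(x-x')}kF_1(x')\,dx'+\frac{e_2}{2m}\,e^{-m|\cdot|}*F_2.
\]
For $\beta\in\{\nu/2,\nu\}$, the operator $\mathcal R$ maps $L^2_\beta$, and the finite measures on $\supp V$, into $L^2_\beta\cap L^\infty(-R_V,R_V)$ with norm $O((1+|k|)^{-1})$. Moreover
\begin{equation}\label{waves}
\Ic_\pm(ye_1)=-(iky\pm y')/m.
\end{equation}

If the proposition is false, there is a sequence for which $\nr{Y_n}_\nu=1$, the first bracket tends to $0$ and the second one is bounded.

Assume that $|\omega_n|\to\infty$ and write $y_n=A_ne^{ik_nx}+B_ne^{-ik_nx}$. The bounds on $\mathcal R$ give $\sup_{\supp V}|Y_n|\lesssim1+|A_n|+|B_n|$. The two exponentials are asymptotically orthogonal in $L^2_\nu$. Hence $|A_n|+|B_n|\simeq1$ and $\mathcal RF_n\to0$ in $L^2_\nu$. By \eqref{waves} on $(x_2,x_2+L)$, we get
\[
2\sqrt L\,\limsup_n|A_n|\le\sup_n\nr{g_{+,n}}_{L^2}\qquad\text{for every }L>0.
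\]
Thus $A_n\to0$. In the same way $B_n\to0$, a contradiction.

We may therefore assume that $\omega_n\to\omega$ and $\mu_n\to\mu$. The equation bounds $Y_n$ in $H^1_{\rm loc}$, and $Y_n-\mathcal Rf_n$ is bounded in $L^2_{\nu/2}$. So a subsequence converges in $L^2_\nu$ and locally uniformly. The limit $Y\ne0$ solves the system with $f=0$, and
\begin{equation}\label{noin}
\ell(q)=0,\qquad \Ic_\pm Y\in L^2(\pm x>x_2).
\end{equation}

If $\omega\ne0$, then $\tilde Y=(p,q+\mu Q/(i\omega))$ solves the system with $\mu=0$. It still satisfies the second condition in \eqref{noin}, since $Q'\in L^2$. As $x\to\pm\infty$,
\[
\tilde Y=(A_\pm e^{ikx}+B_\pm e^{-ikx})e_1+O(e^{-|x|}),
\]
and this expansion may be differentiated. By \eqref{oneside} and \eqref{waves}, $A_+=B_-=0$. The current $\Im(\overline{\tilde Y}\cdot\tilde Y')$ is constant, so $-|B_+|^2=|A_-|^2$. All four coefficients vanish, and \eqref{S} gives $\tilde Y=0$.

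If $\omega=0$, then $L_+p=-\mu Q$ and $Qq'-Q'q$ is a constant $b$. As $x\to\pm\infty$ we have $Qp\to-\mu/4$ and $Qq'\to b$, exponentially fast. Now \eqref{noin} gives $-\mu/4\mp b/2=0$ for both signs. Thus $\mu=b=0$, and $p=0$ by \eqref{S}.

In both cases $p=0$ and $q$ is a multiple of $Q$. Since $\ell(q)=0$, we obtain $Y=0$, a contradiction.
\end{proof}

\section{The Lax Pair}\label{sec:lax}

Outside $\supp V$, equation \eqref{gp} is equivalent to $U_t-W_x+[U,W]=0$, where
\[
U=\begin{pmatrix}-i\la&u\\ \bar u&i\la\end{pmatrix},\qquad
W=2\la U+i\begin{pmatrix}1-|u|^2&u_x\\-\bar u_x&|u|^2-1\end{pmatrix}.
\]
Let $J(\psi)=|\psi_1|^2-|\psi_2|^2$. If $\psi_x=U\psi$ and $\psi_t=W\psi$, then
\begin{equation}\label{J}
\partial_xJ=2\Im\la\,|\psi|^2,\qquad
\partial_tJ=8\Im\la\,\big(\Re\la\,|\psi|^2-\Im(u\bar\psi_1\psi_2)\big).
\end{equation}

\subsection{The Weyl Functions}

For a potential $\phi\in\Ec$ in place of $u$, the system $\psi'=U\psi$ is the eigenvalue equation of the selfadjoint operator
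\[
\mathcal D_\phi=\begin{pmatrix}i\partial_x&-i\phi\\ i\bar\phi&-i\partial_x\end{pmatrix}.
\]
We recall some Weyl theory. For $\la$ in the resolvent set there are independent solutions $\psi_\pm$, square integrable at $\pm\infty$ and unique up to factors. By \eqref{J}, the quotients
\[
s_+=\psi_{+,1}/\psi_{+,2},\qquad s_-=\psi_{-,2}/\psi_{-,1}
\]
map the upper half-plane holomorphically into the unit disc. They extend holomorphically across the real points of the resolvent set, where $|s_\pm|=1$ and $s_+s_-\ne1$. For almost every real $\la$, their boundary values define
\[
r(\la)=\frac{|s_+-\bar s_-|}{|1-s_+s_-|}=\frac{|\psi_{+,1}\bar\psi_{-,1}-\psi_{+,2}\bar\psi_{-,2}|}{|\det(\psi_+,\psi_-)|}\le1.
\]
This number is unchanged if both vectors are multiplied by a matrix of determinant $1$ which preserves $J$.

If $\phi$ is smooth and constant near $\pm\infty$, then $r$ is the modulus of the reflection coefficient. In that case we have the trace formula (see \cite{FT} and \cite[Section 1]{KL})
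\begin{equation}\label{trace}
E_0(\phi)=\frac83\sum_j(1-\la_j^2)^{3/2}+\frac4\pi\int_{|\la|>1}|\la|\sqrt{\la^2-1}\,\log\frac1{1-r^2}\,d\la,
\end{equation}
where the sum runs over the eigenvalues of $\mathcal D_\phi$ in $(-1,1)$.

For $|\tau|=1$ let $M_+=\frac{1+\tau s_+}{1-\tau s_+}$, $M_-=\frac{1+\bar\tau s_-}{1-\bar\tau s_-}$ and $\Phi_\tau=\frac12(M_++M_-)$. Then $\Re\Phi_\tau>0$ in the upper half-plane. On the real axis we have $r=|M_+-\bar M_-|/|M_++M_-|$, whence
\begin{equation}\label{arg}
r=\sup_\tau|\sin\arg\Phi_\tau|.
\end{equation}
Indeed, the inequality $\ge$ is clear. If $|s_\pm|<1$, then $\Re(M_+-M_-)$ has mean zero in $\tau$, and equality holds where it vanishes. If one of $s_\pm$ has modulus $1$, let $\tau$ approach the corresponding pole.

\begin{lemma}[Spectral Data of a Small Potential]\label{lem:spec}
Let $\phi\in\Ec$. Then $\mathcal D_\phi$ has no spectrum in $\{\la^2<1-CE_0(\phi)^{2/3}\}$, and $\int_1^\infty r\,d\la\lesssim E_0(\phi)^{1/2}$.
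\end{lemma}

\begin{proof}
We have
\[
\nr{\mathcal D_\phi\psi}_{L^2}^2=\int\big(|\psi'|^2+|\phi|^2|\psi|^2+2\Re(\phi'\bar\psi_1\psi_2)\big)\ge\nr\psi_{H^1}^2-CE_0(\phi)^{1/2}\nr\psi_{L^4}^2.
\]
The first claim follows from $\nr\psi_{L^4}^2\lesssim\nr\psi_{L^2}^{3/2}\nr{\psi'}_{L^2}^{1/2}$.

Choose smooth $\phi_n$, constant near $\pm\infty$, with $\phi_n\to\phi$ locally uniformly and $E_0(\phi_n)\to E_0(\phi)$. By \eqref{trace}, a subsequence of $r_n$ has a weak limit $r_*$ in $L^2((1,\infty),\la\sqrt{\la^2-1}\,d\la)$, of norm $\lesssim E_0(\phi)^{1/2}$. The Weyl functions converge in the upper half-plane. So the boundary values of the bounded harmonic functions $\arg\Phi_{\tau,n}$ converge weakly. By \eqref{arg}, $|\arg\Phi_\tau|\le\frac\pi2r_*$ almost everywhere, for all $\tau$ in a countable dense set. Using \eqref{arg} again, $r\le\frac\pi2r_*$. We conclude by the Cauchy-Schwarz inequality, since $\int_1^\infty d\la/(\la\sqrt{\la^2-1})<\infty$.
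\end{proof}

\subsection{The Transfer Matrices}

Let $\Omega=[0,\infty)\times(R_V,\infty)$. The constants in the next lemma depend on the bounds of the solutions in $H^1(I_x)$, which are uniform in $t$ and $x$.

\begin{lemma}[Transfer Matrices]\label{lem:transfer}
There is a continuous map $\Psi:\Omega\to SL_2(\C)$, entire in $\la$, with $\Psi_x=U\Psi$ and $\Psi_t=W\Psi$. The matrices $\mathsf T_u(P',P)=\Psi(P')\Psi(P)^{-1}$ have the following properties.
\begin{enumerate}[(i)]
\item They preserve $J$ if $\la$ is real. If $\Im\la\ge0$, they do not decrease $J$ in the direction of increasing $x$. The same holds along the direction $(1,-v)$ in any open region where $2|u|+v\le4\Re\la$.
\item In a box $[t_0,t_1]\times I\subset\Omega$ with $t_1-t_0\le1$ and $|I|=2$, they are bounded by a constant $C_\la$. If $\Re\la=\la_0$, then $C_\la\le e^{C|\la|}$.
\item Let $\tilde u$ be another solution, $n(t)=\nr{u(t)-\tilde u(t)}_{L^2(I)}$, $P_i\in\{t_i\}\times I$ and $\Re\la=\la_0$. Then
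\[
|\mathsf T_u(P_1,P_0)-\mathsf T_{\tilde u}(P_1,P_0)|\le e^{C|\la|}\Big(n(t_0)+n(t_1)+\int_{t_0}^{t_1}n\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Mollify $u$ in $x$. For the mollified function, $U_t-W_x+[U,W]$ consists of the commutator of the mollifier with the cubic term, so it tends to $0$ locally uniformly. Along a subsequence, the mollified derivatives converge in $L^2_{\rm loc}(dt)$ on almost every line $x=y$. Solve the $t$-equation on one such line, and then the $x$-equation. The defect $\Delta=\Psi_t-W\Psi$ vanishes at $x=y$ and solves
\[
\Delta_x=U\Delta+(U_t-W_x+[U,W])\Psi.
\]
So $\Delta\to0$, and the limit $\Psi\in C^0\cap H^1_{\rm loc}$ solves both equations.

By \eqref{J}, for $\Im\la\ge0$,
\[
(\partial_t-v\partial_x)J\ge2\Im\la\,(4\Re\la-2|u|-v)|\psi|^2.
\]
This proves (i) on almost every line, and on every line by continuity.

For (ii), join two points through a line $x=y$ on which $\int_{t_0}^{t_1}|u_x|\,dt\le C$. If $\Re\la=\la_0$, the Hermitian part of $W$ is $O(|\la|+|u_x|)$ and $U=O(|\la|)$.

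For (iii), normalize $\Psi$ and $\tilde\Psi$ to be the identity at $P_0$, and let $X=\tilde\Psi^{-1}\Psi$. Then
\[
X_x=\tilde\Psi^{-1}(U-\tilde U)\Psi,\qquad X_t=\tilde\Psi^{-1}(W-\tilde W)\Psi.
\]
The oscillation of $X(t_i)$ on $I$ is at most $e^{C|\la|}n(t_i)$. Average $X_t$ against a test function on $I$ of integral $1$, and integrate by parts in the terms containing $(u-\tilde u)_x$. The result is at most $e^{C|\la|}n(t)$, and (iii) follows.
\end{proof}

\section{The Incoming Waves}\label{sec:in}

This section contains the main step. We measure the recent history of the solution by
\[
B(t)=\e e^{-c_1t}+\sum_{0\le j\le t}e^{-c_1j}D(t-j)+\int_0^te^{-c_1(t-t')}D(t')\,dt',
\]
where $j$ is an integer. Note that $D\le B\lesssim\e$.

\begin{proposition}[The Incoming Waves]\label{prop:in}
There is $x_2>0$ such that, if $\e$ is small, for all $t\ge0$ there are functions $g_\pm(t)$ with
\[
\nr{\Ic_\pm w(t)-g_\pm(t)}_{\nu,\pm}\lesssim\min(\e,\Tc(vt))+\e B(t),\qquad
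\nr{g_\pm(t)}_{L^2(\pm x>x_2)}\lesssim B(t).
\]
\end{proposition}

The functions $g_\pm$ can be taken measurable in $t$: divide each left side by the corresponding right side and minimize the sum of the squares.

\begin{proof}
By symmetry it suffices to treat $\Ic_+$ when $Q(+\infty)=1$. Fix $t$. If $\Tc(vt)>\e$ we take $g_+=0$, so we assume $\Tc(vt)\le\e$. Fix $\la_0'\in(\frac{2+v}4,\la_0)$. We choose $x_0>R_V+1$ large and then $\e$ small. In particular, $2|u|+v$ and $2Q+v$ are less than $4\la_0'$ for $x>x_0-1$.

\medskip
\emph{Step 1. Transport of the Weyl solutions.} Let $R=x_0+vt$. Define $\phi=u_0$ on $[R,\infty)$ and
\[
\phi(x)=\frac{u_0(R)}{|u_0(R)|}\big(1+(|u_0(R)|-1)e^{x-R}\big)\qquad\text{for }x\le R.
\]
By the Sobolev inequality, $\big||u_0(R)|-1\big|\lesssim\Tc(R)$. Hence $E_0(\phi)\lesssim\Tc(vt)^2$ and $|Q(R)-1|\lesssim\e$. By Lemma \ref{lem:spec}, the interval $[\la_0,\la_*)$ is in the resolvent set of $\mathcal D_\phi$, where $0\le1-\la_*\lesssim\Tc(vt)$.

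Take the Weyl solutions $\psi_\pm$ of $\phi$ at $x=R$, and extend them from the point $(0,R)$ to $\Omega$ by the matrices $\mathsf T_u$. By Lemma \ref{lem:transfer}(ii), $\psi_+(t,\cdot)$ is still square integrable at $+\infty$. So $J(\psi_+)<0$ for $\Im\la>0$. If also $\Re\la>\la_0'$, Lemma \ref{lem:transfer}(i) gives $J(\psi_-)>0$ on the segment from $(0,R)$ to $(t,x_0)$, and then at $(t,x)$ for all $x\ge x_0$. At these points we set
\[
a_+=-ie^{-i\vt}s_+,\qquad a_-=ie^{i\vt}s_-,\qquad \Phi=\frac{1-a_+a_-}{(1-a_+)(1-a_-)}.
\]
Thus $\Phi=\Phi_\tau$ with $\tau=-ie^{-i\vt}$. In the quadrant $\{\Re\la>\la_0',\ \Im\la>0\}$ we have $|a_\pm|<1$ and $\Re\Phi>0$. For real $\la$ the transfer matrices preserve $J$. Hence $|a_\pm|=1$ and $a_+a_-\ne1$ on $[\la_0,\la_*)$, and by \eqref{arg}
\begin{equation}\label{jump}
|\arg\Phi|\le\tfrac\pi2r\qquad\text{almost everywhere on }(1,\infty),
\end{equation}
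where $r$ is the function associated with $\phi$.

\medskip
\emph{Step 2. The Riccati equations.} In Steps 2 to 4, $\la$ lies on the ray $\Gamma=\la_0+i[0,\infty)$. Let
\[
\ka=\sqrt{1-\la^2},\qquad Z=\la+i\ka,\qquad a_0=-1/Z=i\ka-\la,
\]
with $\ka_r:=\Re\ka>0$. On $\Gamma$ we have $\Im\ka\le0$ and $\ka_r^2\ge\Re\ka^2$, so
\begin{equation}\label{onG}
\begin{gathered}
\ka_r\ge\ka_0\max(1,|\la|),\qquad \Re\big(\ka(2\la-v)\big)\ge c_1,\qquad \Re Z\ge\la_0,\\
|Z|\simeq|\la|,\qquad |1-a_0|\ge1,\qquad |1-a_0^2|=2|\ka a_0|\simeq1.
\end{gathered}
\end{equation}
By \eqref{Qtail}, the Lax pair of $Q$ has the two solutions
\begin{equation}\label{explicit}
e^{-\ka(x+2\la t)}\binom{Z^{-1}-iQ}{Z+iQ},\qquad e^{\ka(x+2\la t)}\binom{Z-iQ}{Z^{-1}+iQ}.
\end{equation}
The corresponding quantities are
\begin{equation}\label{aQ}
a^Q_\pm=-\frac{Q\pm iZ^{-1}}{Z\pm iQ}=a_0+O\Big(\frac{e^{-2x}}{|\la|}\Big),\qquad
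\Phi^Q=\frac{2i\la\ka}{2\la^2+2\la Q+Q^2-1}.
\end{equation}
With $z_+=z$ and $z_-=\bar z$, the $x$-equation gives
\[
\mp\partial_xa_\pm=i\big((2\la+\vt_x)a_\pm+Q+z_\pm+(Q+z_\mp)a_\pm^2\big).
\]
Set $\sigma_\pm=a_\pm-a_\pm^Q$ and $G=|z|+|\vt_x|\lesssim\e$. Subtracting the equation for $a_\pm^Q$, we find
\begin{equation}\label{ric}
\begin{gathered}
(2\ka\mp\partial_x)\sigma_\pm=S_\pm+E_\pm,\qquad S_\pm=i(a_0\vt_x+z_\pm+a_0^2z_\mp),\\
|E_\pm|\lesssim\big(|\sigma_\pm|+|\la|^{-1}e^{-2x}\big)\big(|\sigma_\pm|+G\big).
\end{gathered}
\end{equation}
The constant here does not depend on $x_0$. Thus, for $x_0$ large,
\begin{equation}\label{absorb}
|S_\pm+E_\pm|\le\ka_r|\sigma_\pm|+CG
\end{equation}
wherever $|\sigma_\pm|$ is small. If $|\la|$ is large, \eqref{absorb} holds on all of $[x_0,\infty)$, because $|a_\pm|\le1$.

By the contraction principle, the equation for $\sigma_+$ has a solution of size $O(\e)$ on $[x_0,\infty)$. The associated vector satisfies $\partial_x\log\psi_2=-\ka+O(\e+e^{-2x_0})$. It decays, so it is proportional to $\psi_+$. Therefore \eqref{absorb} applies and gives
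\begin{equation}\label{splus}
|\sigma_+(t,x)|\lesssim\int_x^\infty e^{-\ka_r(y-x)}G(t,y)\,dy.
\end{equation}
On $(-\infty,R]$ we have $\phi=e^{i\vt(0,R)}+O(\e)$. The same contraction argument, run from $-\infty$, shows that $a_-(0,R)=a_0+O(\e)$. Since $|Q(R)-1|\lesssim\e$, we obtain $\sigma_-(0,R)=O(\e)$.

\medskip
\emph{Step 3. Loss of memory along the segment.} We claim that
\begin{equation}\label{memory}
|\sigma_-(t,x_0)|\le e^{C|\la|}B(t).
\end{equation}
For $|a|\le1$ and $x\ge x_0$, set
\[
\zeta(a,x)=\frac{Z-iQ}{Z+iQ}\cdot\frac{a-a_-^Q}{1-aa_+^Q}.
\]
Up to a constant factor, this is the ratio of the two coordinates of the vector $(1,-ia)$ in the basis of columns in \eqref{explicit}. Under the Lax flow of $Q$, a displacement $(t',-vt')$ with $t'\ge0$ therefore multiplies $\zeta$ by $e^{-2\ka(2\la-v)t'}$. By \eqref{onG}, this factor has modulus at most $e^{-2c_1t'}$.

We always have $|a-a_-^Q|\lesssim|\zeta|$. Moreover $\zeta$ is uniformly Lipschitz in $a$ on a fixed neighborhood of $a_-^Q$, and on the whole closed disc when $|\la|$ is large.

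Let $n=\lceil t\rceil$. For $0\le j\le n$ put $t_j=\max(t-j,0)$, $y_j=x_0+v(t-t_j)$ and $\zeta_j=\zeta(a_-(t_j,y_j),y_j)$. By Step 2, $|\zeta_n|\lesssim\e$. In the box $[t_{j+1},t_j]\times[y_j,y_j+2]$ we compare $u$ with $\tilde u=e^{i\vt(t_{j+1},y_{j+1})}Q$. Let $D_j$ be the sum of the bracket in Lemma \ref{lem:transfer}(iii) and of $|\vt(t_j,y_j)-\vt(t_{j+1},y_{j+1})|$. Lemma \ref{lem:mod}(i) gives
\[
D_j\lesssim\e,\qquad D_j\lesssim e^{\nu vj}\Big(D(t_j)+D(t_{j+1})+\int_{t_{j+1}}^{t_j}D\Big).
\]
Apply the two transfer matrices to the vector $(1,s_-(t_{j+1},y_{j+1}))$. Both images satisfy $J\ge0$ and have norm at least $e^{-C|\la|}$. So the ratios of their components differ by at most $e^{C|\la|}D_j$. It follows that
\[
|\zeta_j|\le e^{-2c_1(t_j-t_{j+1})}|\zeta_{j+1}|+e^{C|\la|}D_j.
\]
For large $|\la|$ this holds without restriction. For bounded $|\la|$ it holds by induction, since it keeps $\zeta_j=O(\e)$ and so keeps us in the region where $\zeta$ is Lipschitz. Iterating, and using $\nu v\le c_1$ and $D(0)\lesssim\e$, we obtain \eqref{memory}.

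\medskip
\emph{Step 4. Linearization.} From now on all functions are taken at time $t$. By \eqref{absorb} and \eqref{memory}, with a continuity argument when $|\la|$ is bounded,
\[
|\sigma_-(x)|\le e^{C|\la|-\ka_r(x-x_0)}B(t)+C\int_{x_0}^xe^{-\ka_r(x-y)}G(y)\,dy.
\]
Fix $x_1$ so that $\ka_0(x_1-x_0)\ge C+1$. This estimate and \eqref{splus} give, on $x\ge x_1$,
\begin{equation}\label{sbounds}
|\sigma_\pm|\lesssim\e/|\la|,\qquad \nr{\sigma_\pm}_\nu\lesssim B(t)/|\la|,\qquad |\sigma_-(x_1)|\lesssim B(t).
\end{equation}
Denote by $\Oc$ any function of the form $(\e+e^{-\nu x})H$, with $\nr H_\nu\lesssim B(t)$ on the half-line under consideration. By \eqref{ric} and \eqref{sbounds}, $E_\pm=|\la|^{-1}\Oc$ on $x\ge x_1$. Since $\ka_r\ge4\nu$, convolution with $e^{-2\ka_r|x|}$ sends $\Oc$ to $|\la|^{-1}\Oc$.

Define $\sigma^0_\pm=(2\ka\mp\partial_x)^{-1}S_\pm$ on the whole line. The difference $\sigma_\pm-\sigma_\pm^0$ solves \eqref{ric} with source $E_\pm$ only. For the sign $-$, Duhamel's formula also contains a boundary term $O(B(t)e^{-2\ka_r(x-x_1)})$. Hence
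\[
\sigma_\pm=\sigma_\pm^0+|\la|^{-2}\Oc\qquad\text{for }x\ge x_2:=x_1+1.
\]
Let $h=\log\Phi-\log\Phi^Q$, with principal logarithms. At $a_+=a_-=a_0$, both partial derivatives of $\log\Phi$ are equal to $(1-a_0^2)^{-1}$. Taylor's formula gives
\begin{equation}\label{hlin}
h=h^0+|\la|^{-2}\Oc\quad\text{for }x\ge x_2,\qquad h^0=\frac{\sigma_+^0+\sigma_-^0}{1-a_0^2}.
\end{equation}
Now $S_\pm=ia_0(\vt_x-2\la p\pm2\ka\Im z)$ and $1-a_0^2=-2i\ka a_0$. Put $q^\flat=\Im z+\vt-\theta$ and $w^\flat=p+iq^\flat$. Then
\begin{equation}\label{h0}
h^0=\frac{\partial_xq^\flat-2\la p}{2(\la^2-\Lambda^2)}=-\frac12\Big(\frac{\Ic_+w^\flat}{\la-\Lambda}+\frac{\Ic_-w^\flat}{\la+\Lambda}\Big),
\end{equation}
where the quotients denote Fourier multipliers.

\medskip
\emph{Step 5. The Cauchy formula.} Fix $x\ge x_2$. In the quadrant of Step 1, $\Phi^Q$ is the product of $\sqrt{(\la-1)/(\la+1)}$ and of a rational function which is close to $1$ and real on the real axis. So $h$ is holomorphic there, with bounded imaginary part. Moreover $\arg\Phi^Q=\pi/2$ on $[\la_0,1)$ and $\arg\Phi^Q=0$ on $(1,\infty)$.

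We check that $\Im h=0$ on $[\la_0,\la_*)$. Write $a_\pm=e^{iA_\pm}$ on this interval. At $\la_0$, $a_\pm$ is close to $-\la_0+i\ka_0$, so we can take $A_\pm(\la_0)\in(0,\pi)$. Since $|a_\pm|<1$ above the axis, the functions $A_\pm$ are nondecreasing. Since $a_+a_-\neq1$, their sum stays below $2\pi$. Hence
\[
\Phi=\frac i2\,\frac{\sin((A_++A_-)/2)}{\sin(A_+/2)\sin(A_-/2)}\in i(0,\infty),
\]
as claimed. With \eqref{jump} and Lemma \ref{lem:spec}, we obtain
\begin{equation}\label{L1}
\int_{\la_0}^\infty|\Im h|\,d\la\lesssim1-\la_*+\int_1^\infty r\,d\la\lesssim\Tc(vt).
\end{equation}

Let $\varphi_L(\la)=L^2/(L+\la)^2$ with $L\ge1$, and let $b>0$. A holomorphic function with bounded imaginary part is Lipschitz for the hyperbolic metric. So $h(\la+ib)=O(\log(2+|\la|))$ on $\{\Re\la\ge\la_0,\ \Im\la\ge0\}$. By Cauchy's theorem, $h(\la+ib)\varphi_L(\la)$ has the same integral on $\Gamma$, oriented upward, as on $[\la_0,\infty)$. Take imaginary parts and let $b\to0$. Since $h$ is bounded on $\Gamma$, dominated convergence and \eqref{L1} give
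\[
\Big|\Im\int_\Gamma h\,\varphi_L\,d\la\Big|\lesssim\Tc(vt),
\]
uniformly in $L$ and $x\ge x_2$.

On the other hand, \eqref{h0} shows that $h^0(\bar\la)=\overline{h^0(\la)}$. Closing the contour to the right, we get
\[
\Im\int_\Gamma h^0\varphi_L\,d\la=\frac1{2i}\int_{\la_0-i\infty}^{\la_0+i\infty}h^0\varphi_L\,d\la=\frac\pi2\,\varphi_L(\Lambda)\,\Ic_+w^\flat.
\]
This identity between multipliers extends from $L^2$ to $L^2_\nu$ by density. The error in \eqref{hlin} is integrable on $\Gamma$, and $\varphi_L(\Lambda)\to1$ strongly on $L^2_\nu$. Letting $L\to\infty$, we conclude that
\[
\Ic_+w^\flat=O_{L^\infty}(\Tc(vt))+\Oc\qquad\text{on }x\ge x_2.
\]
Finally $w-w^\flat=i(Q-1)(\vt-\theta)$, so $\nr{\Ic_+(w-w^\flat)}_{L^2(x>0)}\lesssim D(t)$ by \eqref{oneside}. If the last term $\Oc$ is $(\e+e^{-\nu x})H$, the proposition holds with $g_+=e^{-\nu x}H+\Ic_+(w-w^\flat)$.
\end{proof}

\section{Asymptotic Stability}\label{sec:proofs}

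\subsection{The Huygens Principle}

\begin{proof}[Proof of Theorem \ref{thm:huy}]
Fix $T\ge0$ and $0<c\le c_1/2$. Let $\nr f_*$ be the norm of $e^{-c|t-T|}f(t)$ in $L^2(0,\infty)$. Then $\nr D_*$ is finite. By Young's inequality,
\[
\nr B_*\lesssim\nr D_*+\e e^{-cT},
\]
uniformly in $c$.

Let $\rho(t)=\min(t,1)e^{-c|t-T|}$ for $t\ge0$ and $\rho(t)=0$ for $t<0$. The pair $\rho(p,q)$ solves \eqref{eqw}, with $\rho\theta'$ in place of $\theta'$ and with a source bounded by $\rho|N|+|\rho'||w|$. Take the Fourier transform in time and apply Proposition \ref{prop:lin} at each frequency, with the transforms of $\rho g_\pm$ given by Proposition \ref{prop:in}. Plancherel's theorem and Lemma \ref{lem:mod} yield
\[
\nr D_*\le C_\eta\Big((\e+c)\nr D_*+\e e^{-cT}+\nr{\min(\e,\Tc(vt))}_*\Big)+C\eta\nr D_*.
\]
Here $C$ does not depend on $\eta$, and neither constant depends on $\e$, $c$ or $T$. We choose $\eta$ small, and then $c$ and $\e_0$ small, to absorb $\nr D_*$.

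Let $0<v'<v$. Splitting the last norm at $t=v'T/v$ gives
\[
\nr D_{L^2(T,T+1)}\lesssim\nr D_*\lesssim\Tc(v'T)+\e e^{-c(1-v'/v)T}.
\]
By Lemma \ref{lem:mod}(ii), this is \eqref{huy} for the speed $v'$. Since $v'<v<2$ are arbitrary, the theorem is proved.
\end{proof}

\subsection{Stability of the Ground State}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Let $Q=Q_V$ and $u=Qf$. At $t=0$ we have $Qf'=(u_0-Q)'-(u_0-Q)Q'/Q$ and $|u_0-Q|\le\e(1+|x|^{1/2})$. So \eqref{LM} and the conservation of energy give
\[
\nr{f'(t)}_{L^2}+\nr{1-|f(t)|^2}_{L^2}\lesssim\e\qquad\text{for all }t.
\]
Then $\nr{|f|-1}_{L^\infty}\lesssim\e$, and \eqref{close} holds with $C\e$ in place of $\e$. By Proposition \ref{prop:ground}, Theorem \ref{thm:huy} applies. We take $v=1$.

The function $u-e^{i\theta}Q$ is bounded in $H^1(I_x)$ and its time derivative is bounded in $H^{-1}(I_x)$, uniformly in $t$ and $x$. It is therefore uniformly H\"older continuous, with exponent $\frac12$ in $x$ and $\frac14$ in $t$. On a unit square, its supremum is thus controlled by the power $\frac14$ of its $L^2$ norm. Hence
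\begin{equation}\label{sup}
|u(t,x)-e^{i\theta(t)}Q(x)|^4\lesssim e^{\nu|x|}\big(\Tc(t)+\e e^{-ct}\big).
\end{equation}
Since $\Tc(t)\to0$, this proves (i).

By \eqref{huy} and the bound $|\theta'|\lesssim\e$,
\[
\int_n^{n+1}|\theta'|\,dt\lesssim\min(\e,\Tc(n))+\e e^{-cn}.
\]
Under the assumption of (ii), $\theta$ therefore converges at the stated rate, and its total variation is at most $C_\alpha(\e+K^{1/\alpha}\e^{1-1/\alpha})$. By Lemma \ref{lem:mod}(i) at $x=0$, we have $|f(t,x)-e^{i\theta(t)}|\lesssim\e(1+|x|^{1/2})$. It follows that
\[
d_0(u(t),Q)\lesssim\e+|e^{i\theta(t)}-1|\qquad\text{and}\qquad|e^{i\theta(0)}-1|\lesssim\e.
\]
This proves (ii) for $t\ge0$. For negative times we consider $\bar u(-t)$.

If $\Tc$ decays exponentially, so does $\theta-\theta_\infty$, and (iii) follows from \eqref{sup}.
\end{proof}

\subsection{Drift of the Phase}

\begin{proof}[Proof of Proposition \ref{prop:drift}]
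Let $Q=Q_V$ and $u_{0,n}=e^{i\varphi(x/n)}Q$, where $\varphi\in C_0^\infty(\R)$ is real, even and nonzero, with $\varphi(0)=0$. Then $d_0(u_{0,n},Q)\to0$, and the tails are uniformly $O(R^{-1/2})$. The energy exceeds $E_V(Q)$ by $O(1/n)$. By \eqref{LM} we can write
\[
(u_n/Q)(nt,nx)=e^{A_n+iS_n},\qquad S_n(0,\cdot)=\varphi,
\]
where $A_n\to0$ uniformly. Moreover $\partial_xA_n$, $\partial_xS_n$ and $\eta_n=n(1-e^{2A_n})$ are bounded in $L^\infty_tL^2_x$. With $Q_n=Q(n\,\cdot)$, equation \eqref{gp} becomes
\begin{align*}
Q_n^2\partial_t\eta_n&=2\partial_x(Q_n^2e^{2A_n}\partial_xS_n),\\
Q_n^2\partial_tS_n&=2Q_n^4\eta_n+n^{-1}\big(\partial_x(Q_n^2\partial_xA_n)+Q_n^2((\partial_xA_n)^2-(\partial_xS_n)^2)\big).
\end{align*}
Suppose that $\sup_{t\ge0}d_0(u_n(t),Q)\to0$ along a subsequence. Then $|S_n(t,x)|\le o(1)+C|x|^{1/2}$. Since $Q_n\to1$ boundedly and almost everywhere, any weak limit solves $\eta_t=2S_{xx}$, $S_t=2\eta$, with $S=\varphi$ and $\eta=0$ at $t=0$. It also satisfies $S(t,0)=0$. But d'Alembert's formula gives $S(t,0)=\varphi(2t)$, a contradiction.
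\end{proof}

\end{document}
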